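\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\renewcommand\labelenumi{(\roman{enumi})}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ev}{ev}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
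\newcommand{\ep}{\varepsilon}

\title{A Clifford theorem for families of maps and\\ a nearly optimal degree bound for curves on hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hase-Liu proved that the space of degree $e$ maps from a curve of genus $g\ge1$ to a smooth degree $d$ hypersurface in $\PP^n$ is irreducible of the expected dimension when both $n$ and $e/g$ are exponentially large in $d$. For every $n\ge2d$ and $g\ge1$, we determine the optimal bound on $e$ up to a factor $1+O(1/n)$ and a bounded additive error. We determine it to within one when $n\le3d-13$ and $g$ is large, and show that it is exactly $2g+1$ when $n$ is large compared to $dg$. The proof combines a version of Clifford's theorem for families of maps with a Chern class inequality for covering families of subvarieties with large Fujita invariant.
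\end{abstract}

\tableofcontents

\section{Introduction}

Fix a smooth projective curve $C$ of genus $g$ and a smooth hypersurface $X\subset\PP^n$ of degree $d\ge2$, both over $\CC$. Each component of the scheme $\Mor_e(C,X)$ of degree $e$ morphisms has dimension at least
\[
\mu=(n+1-d)e+(n-1)(1-g),
\]
the \emph{expected dimension}. We ask how large $e$ must be for $\Mor_e(C,X)$ to be irreducible of dimension $\mu$, whatever $C$ and $X$ are.

For $g=0$, general hypersurfaces were treated by Riedl and Yang \cite{RY}, and arbitrary smooth ones, with $n$ exponential in $d$, by Browning--Vishe \cite{BV} and Browning--Sawin \cite{BS}. For $g\ge1$, Hase-Liu \cite[Theorem 1]{HL24} obtained the conclusion for $n\ge2^d(d-1)+1$ and $e$ at least a quantity of order $2^dd^2g$. Later work on singularities \cite{GHL} and on equidistribution \cite{Burel} also has $n$ exponential in $d$. Over $\mathbb F_q(t)$, Hase-Liu \cite{HL26} has recently made the circle method work with quadratically many variables.

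Throughout, we write
\[
\nu=\lfloor n/2\rfloor,\qquad \ep=2\nu-(n-1)\in\{0,1\},\qquad \gamma=\min(d-1,9).
\]
Here is our main result.

\begin{thm}\label{thm:main}
Let $g\ge1$, $d\ge2$ and $n\ge2d$. Suppose the positive integer $e$ satisfies
\begin{align}
2\nu(e-2g)&>(d-1+\gamma)e,\label{eq:A}\\
\nu(e+1-g)&\ge(d-1)e+\ep+2.\label{eq:B}
\end{align}
Then, for every smooth projective curve $C$ of genus $g$ and every smooth hypersurface $X\subset\PP^n$ of degree $d$, the scheme $\Mor_e(C,X)$ is an irreducible, normal, local complete intersection of dimension $\mu$.
\end{thm}

\begin{rem}
Both inequalities hold if $\nu(e-2g)>(d-1)e$. Thus $e>2dg$ is enough for all $n\ge2d$. In the range $n\ge2^d(d-1)+1$ of \cite{HL24}, it is enough that $e>2g/(1-2^{1-d})$. For cubics and $g\ge2$, this replaces $e\ge(170g+32)/3$ by $e>8g/3$.
\end{rem}

The two inequalities reflect two obstructions: maps factoring through a double cover of $\PP^1$, and maps into linear subspaces of $X$. Let $e_0=e_0(n,d,g)$ be the least integer such that $\Mor_e(C,X)$ is irreducible of dimension $\mu$ for all $e\ge e_0$, all $C$ and all $X$. Put
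\[
\theta_1=\frac{2g(n-1)}{n+1-d},\qquad \theta_2=\frac{\nu(g-1)+\ep}{\nu+1-d}.
\]

\begin{cor}\label{cor:threshold}
Let $g\ge1$, $d\ge2$ and $n\ge2d$.
\begin{enumerate}
\item We have
\[
\max(\theta_1-2,\theta_2)<e_0\le\max\left(\Bigl(1+\frac{\gamma+1}{n-d-\gamma}\Bigr)\theta_1,\ \theta_2\right)+2.
\]
The factor in front of $\theta_1$ is $1+O(1/n)$, with an absolute implied constant.
\item If $n\le3d-13$ and $g$ is large in terms of $d$, then $e_0$ is $\lfloor\theta_2\rfloor+1$ or $\lfloor\theta_2\rfloor+2$.
\item If $n\ge(2g+1)(d-1+\gamma)+2$, then $e_0=2g+1$.
\end{enumerate}
\end{cor}

\begin{rem}
We do not determine $e_0$ exactly in general. For $n$ odd, the double covers show that \eqref{eq:A} cannot be weakened beyond $\gamma=-1$. We have not closed the gap between this value and $\gamma=\min(d-1,9)$.
\end{rem}

Along the way we bound Fujita invariants, which govern the exceptional sets in geometric Manin's conjecture. We write $H$ for the hyperplane class and its pullbacks.

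\begin{defn}
Let $Y\subset\PP^n$ be a positive-dimensional subvariety with a resolution $\widetilde Y$. Its \emph{Fujita invariant} $a(Y,H)$ is the least real $a$ for which $K_{\widetilde Y}+aH$ is pseudo-effective. We set $\bar a(Y)=\max(a(Y,H),1)$, and $\bar a(Y)=1$ if $Y$ is a point.
\end{defn}

A general projection onto $\PP^{\dim Y}$ shows that $K_{\widetilde Y}+(\dim Y+1)H$ is effective, so $\bar a(Y)\le\dim Y+1$.

\begin{cor}\label{cor:fujita}
If $n\ge2d$, every proper subvariety $V\subset X$ of positive dimension has $a(V,H)<a(X,H)=n+1-d$.
\end{cor}

This was shown for $n\ge2^d(d-1)+1$ in \cite{HL24}; see \cite{HL25} for general hypersurfaces.

We now outline the proof, which uses no point counting. By a connectedness argument, it is enough to show that obstructed maps, and maps with base points, occur in codimension at least two. So we need to bound the dimension of an arbitrary family $Z$ of maps.

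Suppose the bundle on $C$ generated by the tangent space of $Z$ has non-zero $H^1$. Serre duality then lifts the maps to a cotangent bundle, whose symplectic form gives a closed $2$-form with values in $H^0(C,K_C)$. A Clifford-type argument shows that the leaves of its kernel lose at most $g+1$ parameters for each dimension lost by the variety they sweep out. After iterating, we reach a family whose dimension is controlled by the Fujita invariant of a subvariety $Y\subset X$. The result, Theorem \ref{thm:clifford}, holds for every smooth projective target. The principle that obstructed families are explained by foliations and Fujita invariants is due to Lehmann, Riedl and Tanimoto \cite{LRT1,LRT2}. What we add is the symplectic argument and the constant $g+1$ that it gives.

It remains to control the subvarieties $Y$. For this we use the Chern class method by which Yu \cite{Yu}, building on Landsberg--Tommasi \cite{LT}, proved the de Jong--Debarre conjecture. We replace his cones of lines by subvarieties coming from the minimal model program, and we use all hook Schur classes to take the deformations of $Y$ into account. For instance, our inequality says that a linear space through a general point of $X$ has dimension $O(n/d)$. This is the reason that $\gamma$ stays bounded.

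\section{A lower bound on $e$}

We begin with the two obstructions. The first is Example 7 of \cite{HL24}, and the second uses the classical linear subspaces of the Fermat hypersurface.

\begin{notation}\label{nota:basic}
Put $m=n-1$, $c=d-1$ and $h=e+1-g$, so that
\[
\mu=e+mh-ce.
\]
For $e\ge2g$ and $l\ge1$, the space $\Mor_e(C,\PP^l)$ has dimension $e+lh$.
\end{notation}

\begin{lem}\label{lem:examples}
Let $g\ge1$, $n\ge2d$ and $e\ge2g$. Suppose that $e$ is even and $e\le\theta_1$, or that $e\le\theta_2$. Then there are $C$ and $X$ for which $\Mor_e(C,X)$ is not irreducible of dimension $\mu$.
\end{lem}

\begin{proof}
It suffices to find a subvariety of dimension at least $\mu$ that is not dense. Every line bundle of degree $e$ is generated by two sections, and $X$ is covered by lines. Hence $\Mor_e(C,X)$ surjects onto $\Pic^e(C)$, and its members cover $X$.

In the first case, let $C$ be a double cover of $\PP^1$. The maps factoring through this cover lie over a single point of $\Pic^e(C)$. They form a family of dimension at least $(n+1-d)e/2+m$, which is at least $\mu$ when $e\le\theta_1$.

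In the second case, let $X$ be the Fermat hypersurface and let $\zeta^d=-1$. If $n$ is odd, the equations $x_{2i+1}=\zeta x_{2i}$ cut out a $\PP^{m-\nu}$ in $X$. If $n$ is even, imposing these equations on all but the last three coordinates cuts out a cone over a plane curve in $X$, and so gives a one-parameter family of subspaces $\PP^{m-\nu}$. The maps into these subspaces do not cover $X$. They form a family of dimension $e+(m-\nu)h+\ep$, which is at least $\mu$ when $e\le\theta_2$.
\end{proof}

\section{Clifford's theorem for families of maps}

In this section and the next, $X\subset\PP^n$ is any smooth projective variety, $g\ge1$ and $e\ge0$.

\begin{notation}
A \emph{family} is a connected complex manifold $Z$ with a holomorphic immersion into $\Mor_e(C,X)$. For $f\in Z$ we have $T_fZ\subset H^0(C,f^*T_X)$, and we let $\cT_f$ be the image of $T_fZ\otimes\cO_C\to f^*T_X$. We do not saturate it, so $\cT_f$ is a globally generated vector bundle.

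We freely replace $Z$ by non-empty connected open subsets. By generic flatness and semicontinuity, we may then assume that the $\cT_f$ form a vector bundle on $C\times Z$ and that
\[
k(Z)=\rk\cT_f,\qquad \delta(Z)=h^1(C,\cT_f)
\]
do not depend on $f$. Given $f$, for general $t\in C$ the evaluation map $\ev_t\colon Z\to X$ is, near $f$, a submersion onto a $k(Z)$-dimensional submanifold with tangent space $\cT_f|_t$.
\end{notation}

If $\omega$ is a form with values in $H^0(C,K_C)$, we write $\omega_t$ for its value at $t\in C$.

\begin{lem}\label{lem:linear}
Let $B$ be a finite-dimensional vector space with an alternating form $\omega\colon B\times B\to H^0(C,K_C)$ whose kernel is zero. If $\omega_t$ has rank $2r$ for general $t$, then $\dim B\le r(g+1)$.
\end{lem}

\begin{proof}
For a finite set $S\subset C$, put $B_S=\bigcap_{t\in S}\ker\omega_t$. Let $b_i$ be the dimension of $B_S$ for a general $S$ of size $i$. For a further general point $t$, the image of $B_S$ in the symplectic space $B/\ker\omega_t$ has dimension $\rho_i=b_i-b_{i+1}$.

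Take general $S$ and $S'$ of sizes $i$ and $g-i$. A section of $K_C$ vanishing at $g$ general points is zero, so $\omega(B_S,B_{S'})=0$. It follows that
\[
\rho_i+\rho_{g-i}\le2r\qquad(0\le i\le g).
\]
Since $\rho_0=2r$, we get $\rho_g=0$. Thus, for general $S$ of size $g$, the space $B_S$ lies in $\ker\omega_t$ for general $t$, and is therefore zero. Hence $\dim B=\rho_0+\dots+\rho_g\le r(g+1)$.
\end{proof}

\begin{prop}\label{prop:step}
Let $Z$ be a family with $\delta(Z)>0$, and let $\Sigma\subset Z$ be a countable union of proper closed analytic subsets. Then there is a family $Z'\subset Z$, not contained in $\Sigma$, with $k(Z')<k(Z)$ and
\[
\dim Z+\delta(Z)\le\dim Z'+\bigl(k(Z)-k(Z')\bigr)(g+1).
\]
\end{prop}

\begin{proof}
Write $k=k(Z)$. Let $\pi\colon I\to Z$ be the vector bundle with fibers $H^0(C,K_C\otimes\cT_f^\vee)$. By Serre duality, $\dim I=\dim Z+\delta(Z)$. Define a $1$-form $\lambda$ on $I$ with values in $H^0(C,K_C)$ by
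\[
\lambda_{(f,\alpha)}(\xi)=\alpha(\pi_*\xi),
\]
and put $\omega=d\lambda$. We work on a dense open subset of $I$ on which the kernel $A\subset T_I$ of $\omega$ has constant rank, and on which the rank $2r$ of $\omega_t$ for general $t$ is constant. As $\omega$ is closed, $A$ is integrable. By Lemma \ref{lem:linear}, its corank is at most $r(g+1)$.

A vertical tangent vector is an element $\alpha'\in H^0(C,K_C\otimes\cT_f^\vee)$, and $\omega(\alpha',\xi)=\alpha'(\pi_*\xi)$. Since $T_fZ$ generates $\cT_f$, no non-zero vertical vector lies in $A$. In particular $r\ge1$, and $\pi$ embeds small pieces of leaves of $A$ into $Z$. Let $Z'$ be the image of such a piece, chosen through a point outside $\pi^{-1}(\Sigma)$. Then
\[
\dim Z+\delta(Z)\le\dim Z'+r(g+1),
\]
so it remains to show that $k(Z')\le k-r$.

Fix a point of the leaf and a general $t\in C$, and trivialize $K_C$ at $t$. Locally, $\ev_t$ is a submersion from $Z$ onto a $k$-dimensional manifold $V$. The form $\lambda_t$ is the pullback of the Liouville form under
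\[
\phi\colon I\to T^*V,\qquad (f,\alpha)\mapsto(f(t),\alpha(t)).
\]
So the image of $d\phi$ contains a symplectic subspace $P$ of dimension $2r$, and $d\phi(A)$ is an isotropic subspace of $P^\perp$. The space $P^\perp$ is symplectic of dimension $2k-2r$, so $\dim d\phi(A)\le k-r$. Projecting to $V$, we see that $\ev_t$ has rank at most $k-r$ on $Z'$.
\end{proof}

\section{From families of maps to Fujita invariants}

For a family $Z$, let $\cV(Z)\subset C\times X$ be the Zariski closure of the union of the graphs of its members. It is irreducible, has dimension at least $k(Z)+1$, and does not change when we shrink $Z$. The leaves above are only analytic, so we need an algebraicity statement. Its proof is the counting argument of Hartshorne \cite{Hartshorne}, used for foliations by Bost \cite{Bost} and Bogomolov--McQuillan \cite{BM}.

\begin{lem}\label{lem:algebraic}
If $\delta(Z)=0$, then $\dim\cV(Z)=k(Z)+1$.
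\end{lem}

\begin{proof}
Fix $f\in Z$ and write $\cT=\cT_f$ and $k=k(Z)$. If $k=0$ then $Z$ is a point, so assume $k\ge1$. A quotient bundle $Q$ of $\cT$ is globally generated and has $H^1(Q)=0$, so Riemann--Roch gives $\deg Q\ge g\rk Q\ge\rk Q$. As we are in characteristic zero, all Harder--Narasimhan slopes of $\Sym^i\cT^\vee$ are therefore at most $-i$.

Let $L$ be ample on $\cV(Z)$, and let $\ell$ be its degree on the graph of $f$. Pull back sections of $L^N$ to $C\times Z$, which is an injective operation, and filter them by order of vanishing along $C\times\{f\}$. A leading term of order $i$ is a section of $\Sym^i(T_fZ)^\vee\otimes L^N|_C$. Over a general $t\in C$, our section is pulled back through the submersion $\ev_t$, so the leading term lies in the subbundle $\Sym^i\cT^\vee\otimes L^N|_C$. Hence
\[
h^0(\cV(Z),L^N)\le\sum_{i\ge0}h^0\bigl(C,\Sym^i\cT^\vee\otimes L^N|_C\bigr)\le\sum_{i\le\ell N}\binom{i+k-1}{k-1}(\ell N+1)=O(N^{k+1}).
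\]
This gives $\dim\cV(Z)\le k+1$.
\end{proof}

Next we use weak positivity, in the following form (\cite[Theorem 4.13]{Campana}, \cite[Theorem 1.1]{Fujino}). Let $\pi\colon U\to C$ be a surjection with connected fibers from a smooth projective variety, and let $\Delta$ be a simple normal crossing $\QQ$-divisor with coefficients in $[0,1]$. Then $\pi_*\cO(N(K_{U/C}+\Delta))$ is nef for sufficiently divisible $N$. In particular, if this sheaf is non-zero, then $K_{U/C}+\Delta$ is pseudo-effective.

\begin{lem}\label{lem:degree}
Suppose $\dim\cV(Z)=k(Z)+1$, and let $V\subset X$ be a very general fiber of $\cV(Z)\to C$. Then $V$ is irreducible and
\[
\dim Z\le\bar a(V)e+k(Z)(1-g)+\delta(Z).
\]
\end{lem}

\begin{proof}
We may assume $k(Z)\ge1$. Let $U\to\cV(Z)$ be a resolution. The meromorphic map $C\times Z\dashrightarrow U$ is defined outside codimension two, so after shrinking $Z$ it is holomorphic. We obtain a family of sections $\sigma_f$ of $U\to C$ whose union is Zariski dense. In particular, the fibers of $U\to C$ are connected, and a very general one is a resolution of the irreducible variety $V$.

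Let $a>\bar a(V)$ be rational, and let $\Delta\sim_\QQ aH$ be a combination of general members of $|H|$ with small positive coefficients. Then $K_{U/C}+\Delta$ is big on a very general fiber, so it is pseudo-effective by weak positivity. Since the sections are Zariski dense, it has non-negative degree on them. This says that the normal bundle $N_f$ of $\sigma_f$ has degree at most $ae$.

The image of $T_fZ\otimes\cO_C\to N_f$ has full rank and is isomorphic to $\cT_f$. Letting $a$ decrease to $\bar a(V)$, we get $\deg\cT_f\le\bar a(V)e$. Now apply Riemann--Roch to $\dim Z\le h^0(C,\cT_f)$.
\end{proof}

\begin{defn}\label{def:moves}
A subvariety $Y$ of a projective variety $V$ \emph{moves in $V$} if there are a smooth projective morphism $\cU\to S$ of smooth varieties and a morphism $\phi\colon\cU\to V$ with the following property. Some fiber of $\cU\to S$ maps birationally onto $Y$, and at some point of this fiber $\phi$ is a submersion to the smooth locus of $V$.
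\end{defn}

Every subvariety containing a very general point of $V$ moves in $V$. Indeed, the subvarieties of $V$ fall into countably many families that have simultaneous resolutions over smooth bases, and we apply generic smoothness to each of them.

\begin{thm}\label{thm:clifford}
Let $Z\subset\Mor_e(C,X)$ be an irreducible subvariety. There are an integer $\delta\ge0$ and subvarieties $Y\subset V\subset X$ of dimensions $p\le k$ such that $Y$ moves in $V$ and
\begin{align}
\dim Z&\le\bar a(V)e+k(1-g)+\delta,\label{eq:RR}\\
\dim Z&\le\bar a(Y)e+p(1-g)+(k-p)(g+1)-\delta.\label{eq:cliff}
\end{align}
If $\delta>0$, then $p<k$. If $\delta=0$ and $V=X$, then $H^1(C,f^*T_X)=0$ for general $f\in Z$.
\end{thm}

\begin{proof}
Pass to a smooth dense open subset of $Z$, and put $\delta=\delta(Z)$, $k=k(Z)$ and $\cV=\cV(Z)$. As $Z$ is algebraic, $\dim\cV=k+1$. Outside a countable union $\Sigma$ of proper closed subsets of $Z$, the graph of a member of $Z$ contains a very general point of $\cV$.

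Apply Proposition \ref{prop:step} as long as possible. The rank drops each time, so we reach a family $Z'\subset Z$, not contained in $\Sigma$, with $\delta(Z')=0$. Writing $p=k(Z')$, we have
\[
\dim Z+\delta\le\dim Z'+(k-p)(g+1),
\]
and $p<k$ if $\delta>0$. By Lemma \ref{lem:algebraic}, $\cY=\cV(Z')$ has dimension $p+1$. It contains a very general point of $\cV$, so it moves in $\cV$.

Let $Y\subset V$ be the fibers of $\cY\subset\cV$ over a very general $t\in C$. Restricting the family $\cU$ of Definition \ref{def:moves} to the fiber over $t$ and shrinking its base, we see that $Y$ moves in $V$. Lemma \ref{lem:degree}, applied to $Z$ and to $Z'$, gives the two inequalities. Finally, if $V=X$, then $\cT_f\subset f^*T_X$ has full rank, so $H^1(C,\cT_f)$ surjects onto $H^1(C,f^*T_X)$.
\end{proof}

\section{Covering families via Chern classes}

From now on, $X\subset\PP^n$ is again a smooth hypersurface of degree $d=c+1\ge2$. The aim of this section is the following statement, which needs no relation between $n$ and $d$.

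\begin{prop}\label{prop:chern}
Let $Y\subset V\subset X$ be subvarieties such that $Y$ moves in $V$. Put
\begin{gather*}
p=\dim Y,\qquad s=\dim V-p,\qquad j=\dim X-\dim V,\\
u=\frac{p+1-\bar a(Y)}{c},\qquad w=\lceil\bar a(Y)\rceil-1,\qquad z=w-j,
\end{gather*}
and suppose that $z\ge1$.
\begin{enumerate}
\item We have $s\ge(1-u)c$.
\item If $c\ge2$, $\tau\ge1$ and $\tau u<1$, then
\[
1+(\tau+1)(1+\tau+\dots+\tau^{z-1})\le\frac{1+u}{1-\tau u}\left(\frac{c+\tau}{c-1}\right)^{s}.
\]
\end{enumerate}
\end{prop}

Taking $Y=V$ in (i), we find that $u\ge1$ or $z\le0$. In other words:

\begin{cor}\label{cor:dichotomy}
A subvariety $V\subset X$ of dimension $k$ satisfies $\bar a(V)\le k+1-c$ or $\bar a(V)\le\min(k+1,n-k)$.
\end{cor}

For $\QQ$-Cartier classes, we write $D\le D'$ if $D'-D$ is $\QQ$-linearly equivalent to an effective divisor. Our first step finds large subvarieties on which $-K_Y$ behaves like a multiple of $H$. We will use the following fact \cite[Theorem 18.22]{Kollar}: if $(U,\sum b_iB_i)$ is log canonical at $x\in\bigcap B_i$, and $K_U$ and the effective Weil divisors $B_i$ are $\QQ$-Cartier at $x$, then $\sum b_i\le\dim U$.

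\begin{lem}\label{lem:mmp}
Let $\widetilde Y$ be a resolution of a subvariety $Y\subset\PP^n$, and let $0<a<a(Y,H)$ be rational. Let $D$ be a nef divisor with $D\le K_{\widetilde Y}+\lambda H$, where $\lambda$ is an integer. Then some blow-up of $\widetilde Y$ contains subvarieties $W$ of dimension $\lceil a\rceil-1$, with Zariski dense union, such that
\[
D|_W\le(\lambda-a)H|_W.
\]
\end{lem}

\begin{proof}
Let $\Delta=\frac aN(H_1+\dots+H_N)$, where $N>a$ and the $H_i$ are pullbacks of general hyperplanes. The pair $(\widetilde Y,\Delta)$ is klt and $K_{\widetilde Y}+\Delta$ is not pseudo-effective. By \cite[Corollary 1.3.3]{BCHM}, a minimal model program ends with a $\QQ$-factorial klt pair $(Y',\Delta')$ and a Mori fibration. Write $H'$ for the transform of $H$ and $\Phi$ for a general fiber, so that $-(K_{Y'}+aH')$ is ample on $\Phi$. Blowing up $\widetilde Y$ preserves the hypothesis on $D$, so we may assume that $q\colon\widetilde Y\to Y'$ is a morphism.

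On the smooth variety $q^{-1}(\Phi)$, the class $K+(\dim\Phi+1)H$ is effective, while $K+aH$ pushes forward to an anti-ample class. Hence $\dim\Phi\ge\lceil a\rceil-1$.

Let $B\subset Y'$ be the base locus of the transform of the system of hyperplanes. It lies on the transform of every $H_i$. Cut a component of $B$ down to points by general hyperplane sections of $Y'$ and apply the fact quoted above. This shows that $B$ has codimension at least $a$, and hence at least $\lceil a\rceil$. So a general complete intersection in $\Phi$ of dimension $\lceil a\rceil-1$ misses $B$. Let $W$ be a component of its strict transform. Then $q^*H'$ and $H$ agree on $W$.

Finally, write
\[
(\lambda-a)q^*H'-D=q^*q_*(K_{\widetilde Y}+\lambda H-D)+(q^*q_*D-D)-q^*(K_{Y'}+aH').
\]
The first term on the right is effective by hypothesis, and the second by the negativity lemma. A general $W$ is not contained in their supports. The class $-q^*(K_{Y'}+aH')$ is semiample on $W$, so the result follows.
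\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:chern}]
Since $w\ge1$, we have $\bar a(Y)=a(Y,H)>1$. Choose a rational $a$ slightly smaller than $a(Y,H)$, with $\lceil a\rceil-1=w$. We prove (i) and (ii) with $u=(p+1-a)/c$, which suffices by letting $a$ increase to $a(Y,H)$.

\emph{Step 1: a chain of bundles.} Let $\widetilde Y$ be a resolution of $Y$ that dominates the fiber in Definition \ref{def:moves} and on which the Gauss maps of $Y$ and $V$ are morphisms. Let $\cN_Y$ and $\cN_V$ be the quotients of $\cO^{n+1}$ by the affine tangent spaces. They are globally generated bundles of ranks $n-p$ and $r=j+1$. The gradient of the equation of $X$ vanishes nowhere on $X$ and kills these tangent spaces, so we have surjections
\[
\cN_Y\to\cN_V\to\cO(cH).
\]
The differential of $\widetilde Y\to\PP^n$ maps $T_{\widetilde Y}$ generically isomorphically to the kernel of $T_{\PP^n}|_{\widetilde Y}\to\cN_Y(H)$. Taking determinants gives
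\begin{equation}\label{eq:gauss}
c_1(\cN_Y)\le K_{\widetilde Y}+(p+1)H.
\end{equation}

Each tangent vector to the base $S$ in Definition \ref{def:moves} gives, through $d\phi$, a global section of $\cN_Y(H)$. These sections lie in the kernel of $\cN_Y(H)\to\cN_V(H)$ and span it generically. Choose $s$ of them that form a basis at the generic point, and divide by them one at a time. Each quotient defines a rational map to a Grassmannian. After blowing up $\widetilde Y$ to resolve these maps, we get surjections of vector bundles
\[
\cN_Y=\cN_0\to\cN_1\to\dots\to\cN_s=\cN_V,
\]
where the kernel of $\cN_{i-1}\to\cN_i$ is $\cO(E_i-H)$ for an effective divisor $E_i$.

By Lemma \ref{lem:mmp} and \eqref{eq:gauss}, after a further blow-up there is a subvariety $W$ of dimension $w$, not contained in any $E_i$, with $H^w\cdot W>0$ and
\begin{equation}\label{eq:c1}
c_1(\cN_Y)|_W\le ucH|_W,\qquad\text{and hence}\qquad c_1(\cN_V)|_W\le(uc+s)H|_W.
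\end{equation}
For a class $\xi=\sum\xi_i$, with $\xi_i$ of codimension $i$, put
\[
\langle\xi\rangle=\frac1{H^w\cdot W}\sum_{i=0}^w\xi_i\cdot H^{w-i}\cdot W.
\]
We use that products of Schur classes of globally generated bundles have non-negative degree on effective cycles. This follows from Kleiman transversality on products of Grassmannians; see \cite[Chapters 12 and 14]{Fulton}. For $l\ge1$ and $i\ge0$, let $\sigma_{l,i}$ be the Schur polynomial of the hook $(l,1^i)$ in the Chern roots of a bundle. Thus $\sigma_{1,i}=c_{i+1}$, the $\sigma_{l,0}$ are the complete symmetric polynomials, and $\sigma_{l,i}=0$ if $i$ is at least the rank. Pieri's rule reads
\begin{equation}\label{eq:pieri}
\sigma_{l,0}\,c_{i+1}=\sigma_{l+1,i}+\sigma_{l,i+1}.
\end{equation}

\emph{Step 2: proof of (i).} This step is Yu's argument \cite[Section 3]{Yu}. All classes in it are those of $\cN_V$. As $\cN_V^\vee(cH)$ has a nowhere vanishing section,
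\begin{equation}\label{eq:root}
\sum_{i=0}^r(-1)^ic_i\cdot(cH)^{r-i}=0.
\end{equation}
The hypothesis $z\ge1$ means $r\le w$, so $\sum_i(-1)^ic^{-i}\langle c_i\rangle=0$. By \eqref{eq:pieri} and \eqref{eq:c1},
\[
0\le\langle c_i\rangle\le\langle c_1c_{i-1}\rangle\le(uc+s)\langle c_{i-1}\rangle\qquad(1\le i\le r).
\]
If $uc+s<c$, the numbers $c^{-i}\langle c_i\rangle$ are non-increasing, and the first step is strict. Their alternating sum is then positive, a contradiction.

\emph{Step 3: proof of (ii).} For a globally generated bundle $\cN$ with Chern roots $x_1,x_2,\dots$, define
\[
\Theta(\cN)=\prod_\alpha\frac{1+x_\alpha/c}{1-\tau x_\alpha/c}=1+(\tau+1)\sum_{l\ge1,\ i\ge0}\tau^{l-1}c^{-l-i}\sigma_{l,i}(\cN).
\]
The second equality follows from \eqref{eq:pieri}. We estimate $\langle\Theta\rangle$ at the two ends of the chain and at each link.

For $\cN_V$, we claim that
\[
(cH)^{r+l-1}=\sum_{i=0}^{r-1}(-1)^i\sigma_{l,i}\cdot(cH)^{r-1-i}\qquad(l\ge1).
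\]
For $l=1$ this is \eqref{eq:root}. To pass from $l$ to $l+1$, multiply by $cH$, substitute for $(cH)^r$ on the right using \eqref{eq:root}, and apply \eqref{eq:pieri}. If $l\le z$, then $r+l-1\le w$, and we obtain $1\le\sum_ic^{-l-i}\langle\sigma_{l,i}\rangle$. Therefore
\begin{equation}\label{eq:end}
\langle\Theta(\cN_V)\rangle\ge1+(\tau+1)(1+\tau+\dots+\tau^{z-1}).
\end{equation}

For $\cN_Y$, every Schur class of degree $N$ occurs in $c_1^N$. So \eqref{eq:c1} gives $\sum_{l+i=N}\langle\sigma_{l,i}\rangle\le\langle c_1^N\rangle\le(uc)^N$. Since $\tau\ge1$,
\begin{equation}\label{eq:start}
\langle\Theta(\cN_Y)\rangle\le1+(\tau+1)\sum_{N\ge1}\tau^{N-1}u^N=\frac{1+u}{1-\tau u}.
\end{equation}

Lastly, write $\Theta_i=\Theta(\cN_i)$. Multiplicativity gives $(c-\tau(E_i-H))\Theta_{i-1}=(c+E_i-H)\Theta_i$, that is,
\[
(c+\tau H)\Theta_{i-1}-(c-H)\Theta_i=E_i\cdot(\tau\Theta_{i-1}+\Theta_i).
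\]
The bracket of the right-hand side is non-negative. Also $0\le\langle H\Theta_i\rangle\le\langle\Theta_i\rangle$ for every $i$, because multiplying by $H$ only discards the term of codimension $w$. Hence
\[
(c-1)\langle\Theta_i\rangle\le(c+\tau)\langle\Theta_{i-1}\rangle\qquad(1\le i\le s).
\]
Together with \eqref{eq:end} and \eqref{eq:start}, this proves (ii).
\end{proof}

\section{Putting the estimates together}

We now assume the hypotheses of Theorem \ref{thm:main} and use Notation \ref{nota:basic}. Note that $\nu\ge c+1$, $e>2g$ and $h\ge3$. Condition \eqref{eq:B} can be written as
\begin{equation}\label{eq:B'}
e+(m-\nu)h\le\mu-2-\ep.
\end{equation}

\begin{prop}\label{prop:codim}
Let $0\le b\le e$ and let $Z\subset\Mor_{e-b}(C,X)$ be an irreducible subvariety. If $b=0$, assume that $H^1(C,f^*T_X)\ne0$ for all $f\in Z$. Then $\dim Z+b\le\mu-2$.
\end{prop}

\begin{proof}
Take $\delta$, $Y$ and $V$ from Theorem \ref{thm:clifford}, applied in degree $e-b$. Since $\bar a\ge1$, the right-hand sides of \eqref{eq:RR} and \eqref{eq:cliff}, taken in degree $e$, are upper bounds for $\dim Z+b$.

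\emph{Suppose first that $\delta=0$.} If $V=X$, then $b\ge1$ by the last part of Theorem \ref{thm:clifford}. As $\bar a(X)=n+1-d\ge3$, \eqref{eq:RR} in degree $e-b$ gives $\dim Z+b\le\mu-2b$. If $k<m$, we use Corollary \ref{cor:dichotomy}. In its first alternative,
\[
\dim Z+b\le e+kh-ce\le\mu-h.
\]
In its second, $\bar a(V)\le\lfloor(n+1)/2\rfloor=m-\nu+1$ and $k\ge\bar a(V)-1$. Then \eqref{eq:B'} gives
\[
\dim Z+b\le e+(\bar a(V)-1)h\le\mu-2.
\]

\emph{Suppose now that $\delta>0$.} Define $s,j,u,w,z$ as in Proposition \ref{prop:chern}, so that $s\ge1$ and $u\ge0$. We can rewrite \eqref{eq:cliff} as
\[
\dim Z+b\le\mu-\delta-Q,\qquad Q=s(e-2g)+jh-(1-u)ce.
\]
As the left-hand side is an integer, it suffices to show $Q>0$. Put $\kappa=\gamma/c\le1$. By \eqref{eq:A} and \eqref{eq:B}, we have $e-2g>(1+\kappa)ce/(2\nu)$ and $h>ce/\nu$. So $Q>0$ as soon as
\begin{equation}\label{eq:goal}
(1+\kappa)s+2j\ge2\nu(1-u).
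\end{equation}
This is clear for $u\ge1$, so assume $u<1$. Let $\beta=p-w$, an integer with $0\le\beta\le uc$. Then $m=z+\beta+s+2j$, and \eqref{eq:goal} is equivalent to
\begin{equation}\label{eq:goal'}
z+\beta+\ep\le\kappa s+2\nu u.
\end{equation}
Since $u<1$, Corollary \ref{cor:dichotomy} for $Y$ gives $w\le m-p=s+j$. Equivalently,
\begin{equation}\label{eq:half}
2(s+j)\ge m-\beta=2\nu-\ep-\beta.
\end{equation}
We distinguish four cases. In the last three, $\kappa=9/c$.

\emph{Case 1: $c\le9$.} Here $\kappa=1$. From \eqref{eq:half} we get $2(s+j)\ge2\nu-2\beta$, using parity if $\beta=0$. As $\beta\le\nu u$, this gives \eqref{eq:goal}.

\emph{Case 2: $c\ge10$ and $u\ge2/3$.} By \eqref{eq:half}, $s+j\ge(m-uc)/2\ge c/2$, so $\kappa(s+j)\ge1$. Hence
\[
(1+\kappa)s+2j\ge(1+\kappa)(s+j)\ge\frac{m-uc}2+1\ge\nu\Bigl(1-\frac u2\Bigr)\ge2\nu(1-u).
\]

\emph{Case 3: $c\ge10$, $u<2/3$ and $z\ge1$.} Apply Proposition \ref{prop:chern}(ii) with $\tau=4/3$. Its left-hand side is $7\tau^z-6\ge\frac52\tau^z\ge\tau^{z+3}$. For the right-hand side, we have
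\[
\log\frac{c+4/3}{c-1}\le\frac{7/3}{\sqrt{(c+4/3)(c-1)}}\le\frac7{3c},\qquad
\log\frac{1+u}{1-4u/3}\le\frac{3u}2\log15.
\]
The second estimate holds because the function on its left is convex on $[0,2/3]$. Since $\log\tau>0.28$ and $\log15<2.71$, we get $z+3\le9s/c+15u$, and so
\[
z+1\le\kappa s+12u.
\]
This implies \eqref{eq:goal'}, because $2\nu u-\beta\ge(c+2)u\ge12u$.

\emph{Case 4: $c\ge10$, $u<2/3$ and $z\le0$.} As $2\nu u\ge2\beta$, the inequality \eqref{eq:goal'} holds unless $z=\beta=0$, $\ep=1$ and $\kappa s<1$. In that situation we bound $\dim Z+b$ directly. We have $j=p$ and $s<c$, so Corollary \ref{cor:dichotomy} gives $\bar a(V)\le p+1$. Also $\bar a(Y)\le p+1$. Averaging \eqref{eq:RR} and \eqref{eq:cliff} yields
\[
\dim Z+b\le e+ph+s.
\]
Now $m=2p+s$, so $p=m-\nu-(s-1)/2$. Since $h\ge2$, the bound is at most $e+(m-\nu)h+1$, which is at most $\mu-2$ by \eqref{eq:B'}.
\end{proof}

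\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $F$ be the equation of $X$, and fix a Poincar\'e bundle on $C\times\Pic^e(C)$. Since $e>2g$, the pairs $(L,x)$ with $L\in\Pic^e(C)$ and $x\in H^0(C,L)^{n+1}$ form a vector bundle over $\Pic^e(C)$. Its total space is smooth of dimension $g+(n+1)h$. Let $M$ be the subscheme defined by $F(x)=0$ in $H^0(C,L^d)$. It is the zero scheme of a section of a bundle of rank $de+1-g$, so each of its components has dimension at least $\mu+1$. It is connected, because scaling $x$ contracts it onto the zero section.

The open subscheme of $M$ on which $x$ has no base point is a $\mathbb G_m$-torsor over $\Mor_e(C,X)$. Over the maps with $H^1(C,f^*T_X)=0$, it is smooth of dimension $\mu+1$. The rest of $M$ is the union of the following sets:
\begin{enumerate}
\item the part over the maps with $H^1(C,f^*T_X)\ne0$;
\item for each $1\le b\le e$, the part where $x\ne0$ has a base divisor of degree $b$, which has dimension at most $1+b+\dim\Mor_{e-b}(C,X)$;
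\item the zero section, which has dimension $g$.
\end{enumerate}
By Proposition \ref{prop:codim} and \eqref{eq:B'}, all of these have dimension at most $\mu-1$.

Thus $M$ has pure dimension $\mu+1$, so it is a local complete intersection, and it is smooth in codimension one. By Serre's criterion it is normal, and being connected it is irreducible. The base point free locus is a dense open subscheme of $M$, so $\Mor_e(C,X)$ is non-empty and has the stated properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:threshold}]
Since $\theta_1\ge2g$, Lemma \ref{lem:examples} applies to the largest even $e\le\theta_1$. This gives $e_0>\theta_1-2$ and $e_0\ge2g+1$. If $\theta_2\ge2g$, the lemma also applies to $e=\lfloor\theta_2\rfloor$. So $e_0>\theta_2$ in every case.

For the upper bounds, \eqref{eq:B} says $e\ge\theta_2+2/(\nu-c)$, and so it holds for $e\ge\lfloor\theta_2\rfloor+2$. Condition \eqref{eq:A} says $e>4g\nu/(2\nu-c-\gamma)$, and
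\[
\frac{4g\nu}{2\nu-c-\gamma}\le\frac{2g(n-1)}{n-d-\gamma}=\Bigl(1+\frac{\gamma+1}{n-d-\gamma}\Bigr)\theta_1.
\]
This proves (i). In (ii) we have $\gamma=9$ and $2\nu<3c-9$, which is equivalent to $4\nu/(2\nu-c-9)<\nu/(\nu-c)$. So for large $g$, condition \eqref{eq:A} follows from $e>\theta_2$. In (iii) we have $2\nu>(2g+1)(c+\gamma)$, which gives \eqref{eq:A} for all $e\ge2g+1$. For such $e$ we also have $h\ge(e+3)/2$ and $\nu\ge3c$, which gives \eqref{eq:B}.
\end{proof}

\section{Application to the Fujita invariant}

We finish by deducing Corollary \ref{cor:fujita}. Let $n\ge2d$, and let $V\subset X$ have dimension $k$ with $1\le k\le n-2$. By Corollary \ref{cor:dichotomy},
\[
a(V,H)\le\max\bigl(k+2-d,\ \min(k+1,n-k)\bigr)\le\max\Bigl(n-d,\frac{n+1}2\Bigr)<n+1-d.
\]
As $-K_X=(n+1-d)H$, this is the statement $a(V,-K_X|_V)<1$ in the normalization of \cite{HL24}.

\begin{thebibliography}{99}

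\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~D.~Hacon and J.~McKernan, Existence of minimal models for varieties of log general type, \emph{J. Amer. Math. Soc.} 23 (2010).

\bibitem{BM} F.~Bogomolov and M.~McQuillan, Rational curves on foliated varieties, in \emph{Foliation Theory in Algebraic Geometry}, Springer, 2016.

\bibitem{Bost} J.-B.~Bost, Algebraic leaves of algebraic foliations over number fields, \emph{Publ. Math. IH\'ES} 93 (2001).

\bibitem{BS} T.~Browning and W.~Sawin, Free rational curves on low degree hypersurfaces and the circle method, \emph{Algebra Number Theory} 17 (2023).

\bibitem{BV} T.~Browning and P.~Vishe, Rational curves on smooth hypersurfaces of low degree, \emph{Algebra Number Theory} 11 (2017).

\bibitem{Burel} A.~Burel, Equidistribution of curves in hypersurfaces of low degree, arXiv:2611.17120.

\bibitem{Campana} F.~Campana, Orbifolds, special varieties and classification theory, \emph{Ann. Inst. Fourier} 54 (2004).

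\bibitem{Fujino} O.~Fujino, Notes on the weak positivity theorems, in \emph{Algebraic Varieties and Automorphism Groups}, Adv. Stud. Pure Math., 2017.

\bibitem{Fulton} W.~Fulton, \emph{Intersection Theory}, 2nd ed., Springer, 1998.

\bibitem{GHL} J.~Glas and M.~Hase-Liu, Terminal singularities of the moduli space of curves on low degree hypersurfaces and the circle method, arXiv:2412.14923.

\bibitem{Hartshorne} R.~Hartshorne, Cohomological dimension of algebraic varieties, \emph{Ann. of Math.} 88 (1968).

\bibitem{HL24} M.~Hase-Liu, A higher genus circle method and an application to geometric Manin's conjecture, arXiv:2402.10498.

\bibitem{HL25} M.~Hase-Liu, A converse to geometric Manin's conjecture for general low degree hypersurfaces and Poincar\'e duality, arXiv:2501.12506.

\bibitem{HL26} M.~Hase-Liu, Birch's theorem over function fields with quadratically many variables, arXiv:2608.27285.

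\bibitem{Kollar} J.~Koll\'ar et al., \emph{Flips and Abundance for Algebraic Threefolds}, Ast\'erisque 211 (1992).

\bibitem{LT} J.~M.~Landsberg and O.~Tommasi, On the Debarre--de Jong and Beheshti--Starr conjectures on hypersurfaces with too many lines, \emph{Michigan Math. J.} 59 (2010).

\bibitem{LRT1} B.~Lehmann, E.~Riedl and S.~Tanimoto, Non-free sections of Fano fibrations, arXiv preprint, 2023.

\bibitem{LRT2} B.~Lehmann, E.~Riedl and S.~Tanimoto, Non-free curves on Fano varieties, arXiv:2304.05438.

\bibitem{RY} E.~Riedl and D.~Yang, Kontsevich spaces of rational curves on Fano hypersurfaces, \emph{J. Reine Angew. Math.} 748 (2019).

\bibitem{Yu} C.~Yu, Dimensions of Fano schemes of lines on hypersurfaces, arXiv:2610.38812.

\end{thebibliography}

\end{document}
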